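\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[ruled,nofillcomment]{algorithm2e}
\usepackage[utf8]{inputenc}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Convergent box enclosures and the uncomputability of the metric entropy
of smooth conservative systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Milnor asked whether the entropy of an explicitly given dynamical system can be
computed up to a prescribed error. For the metric entropy of smooth
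area-preserving maps, numerical estimates are routine, but no method with an
error guarantee is known.

We show that no such method exists. A box scheme with one evaluation of the
system per box produces rigorous upper bounds that converge to the entropy, but
no algorithm approximates the entropy of all $C^\infty$ area-preserving
diffeomorphisms of the two-torus within $1/2$. The reason is that the metric
entropy is discontinuous in the $C^\infty$ topology on every closed surface.
In dimension three, we obtain a single computable diffeomorphism whose entropy
is not a computable number.
\end{abstract}

{\bf AMS classification numbers:} 37M25, 37C40, 37A35, 03D78

\section{Introduction}

The Kolmogorov--Sinai entropy, or metric entropy, is the standard measure of
chaos in a volume-preserving system. In the note \cite{Mi02} from 2002, Milnor
asked whether the topological or the metric entropy of an explicit system can be
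computed, at least in principle, with a given maximal error.

Most of the literature on this question deals with the topological entropy.
It is uncomputable for cellular automata (see \cite{HKC92}) and for piecewise
affine maps in dimension four (see \cite{Ko01}), and it is computable for
one-tape Turing machines (see \cite{Je13}). Further results can be found in
\cite{BW23} and \cite{GHRS19}. The metric entropy of a smooth conservative map
is an integral of Lyapunov exponents (see \cite{Pe77}). Subadditivity therefore
yields upper bounds, which can be evaluated by spatial integration of
derivatives (see \cite{AD99}). No general source of matching lower bounds has
been found.

\medskip

This difficulty is tied to a problem in smooth ergodic theory. The topological
entropy of $C^\infty$ surface diffeomorphisms is continuous (see \cite{Ne89}).
The metric entropy of area-preserving diffeomorphisms is discontinuous in the
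$C^1$ topology by the theorem of Ma\~n\'e and Bochi (see \cite{Bo02}), but the
perturbations in that proof are large in $C^2$. In higher regularity,
discontinuities of Lyapunov exponents are known for linear cocycles (see
\cite{BV17}, \cite{WY13} and the survey \cite{Vi20}), and they have been studied
for varying invariant measures (see \cite{Bu26}). As far as we know, it has
remained open for every $r\in[2,\infty]$ whether the metric entropy of
area-preserving surface diffeomorphisms is continuous in the $C^r$ topology.

\medskip

Our upper bounds build on a result of Rieger \cite{Ri17} on the subdivision
algorithm from \cite{DH97} and its rigorous version from \cite{Ju00}. He showed
that a crude overapproximation of the dynamics on a box cover, built from one
function value or one Euler step per box, yields convergent enclosures of
attractors. His proof traps the output between the exact object and an idealized
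approximation. We apply this idea to the number of boxes that can be reached
from a given box, and obtain a derivative-free scheme that converges to the
metric entropy from above (Theorem \ref{thm:conv}).

We then show that one-sided convergence is the most any algorithm can achieve.
On every closed surface, there is a smooth one-parameter family of
area-preserving diffeomorphisms in which the entropy jumps from above $3/2$ to
arbitrarily small values (Theorem \ref{thm:jump} and Corollary
\ref{cor:surfaces}). Together with the box scheme, this gives a negative answer
to Milnor's question for the metric entropy of $C^\infty$ conservative systems
(Theorems \ref{thm:noalg} and \ref{thm:single}).

The family is built on the chaotic island of Berger and Turaev \cite{BT19},
which goes back to Przytycki \cite{Pr82}. Cancelling expansion by exchanging
stable and unstable directions is the idea of Ma\~n\'e and Bochi. What is new is
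that the exchange is not performed by the perturbation. It is built into the
unperturbed map as an exact time reversal, at a place that the chaotic orbits
cannot reach, and the perturbation only opens a narrow passage to this place.

\medskip

Section \ref{sec:box} treats the box scheme, first in abstract form and then for
maps and for flows. Section \ref{sec:jump} contains the discontinuity, and
Section \ref{sec:comp} combines the two parts.

\section{Setting and notation}

We write $\T^d=\R^d/\Z^d$, use the Euclidean norm $\|\cdot\|$, and denote closed
balls by $B_r(x)$, with $B_r:=B_r(0)$. For a linear map $T$ with singular values
$\sigma_1,\ldots,\sigma_d$, we set
\[\Delta(T):=\prod_{i=1}^d\max\{1,\sigma_i\}=\max_{0\le i\le d}\|\wedge^iT\|.\]
The function $\Delta$ is submultiplicative and at least one.

Apart from textbook material, we rely on the following two results.
\begin{itemize}
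\item[(E1)] Let $f$ be a $C^2$ diffeomorphism of a closed Riemannian manifold
that preserves a smooth probability measure $\nu$. By the subadditive ergodic
theorem, $\frac1n\log\Delta(Df^n)$ converges almost everywhere and in $L^1$ to a
function $\Lambda_f$, which does not depend on the metric, and every invariant
Borel set $Z$ satisfies
\[\int_Z\Lambda_f\,d\nu=\inf_{n\ge1}\frac1n\int_Z\log\Delta(Df^n)\,d\nu.\]
By Pesin's formula \cite{Pe77}, the metric entropy of $f$ with respect to $\nu$
is $h(f)=\int\Lambda_f\,d\nu$.
\item[(E2)] Suppose in addition that the manifold is a surface and that
$\Lambda_f>0$ almost everywhere on an invariant Borel set $K$. For almost every
$z\in K$, the unstable manifold $W^u(z)$ is an injectively immersed $C^1$ curve,
which depends measurably on $z$ and satisfies $f(W^u(z))=W^u(f(z))$. Under
backward iteration, its points approach the orbit of $z$ and its tangent vectors
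tend to zero. Moreover, $W^u(z)\subset\overline K$, because the conditional
measures of $\nu|_K$ on unstable manifolds are equivalent to arc length (see
\cite{Pe77} and \cite[Theorem A and Corollary 6.1.4]{LY85}).
\end{itemize}
We abbreviate $h_n(f):=\frac1n\int\log\Delta(Df^n)\,d\nu$, so that
$h(f)=\inf_nh_n(f)$. In particular, $h$ is upper semicontinuous.

The next definition says what it means for a map to be given explicitly.

\begin{definition}
A program for a $C^\infty$ map of $\T^d$ is a Turing machine that evaluates the
map and all its partial derivatives at rational points to any requested
accuracy, and that returns an upper bound for the $C^k$ norm for every $k$.
A map is called computable if it has a program.
\end{definition}

\section{Enclosures of the entropy}\label{sec:box}

Throughout this section, $f$ is a volume-preserving $C^2$ diffeomorphism of
$\T^d$, and $L\ge2$ is a bound for $\|Df\|$ and $\|D^2f\|$. The chain rule gives
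$\|D^2f^n\|\le L^{2n}$.

\subsection{An abstract scheme}

As in \cite{Ri17}, we first isolate the properties of an overapproximation that
matter for convergence.

\begin{definition}
Let $r>0$ and $c\ge1$. A set-valued map $\Phi$ on $\T^d$, which has Borel values
and is constant on the elements of a finite Borel partition, is called an
$(r,c)$-enclosure of $f$ if
\[B_r(f(x))\subset\Phi(x)\subset B_{cr}(f(x))\quad\forall\,x\in\T^d.\]
For such a map, we define
\[H_n(\Phi):=\frac1n\int_{\T^d}\log\frac{\vol\Phi^{n+1}(x)}{\vol B_{r/2}}\,dx.\]
\end{definition}

We will always assume that
\begin{equation}\label{small}
n\ge2\quad\text{and}\quad crL^{2n+1}\le1.
\end{equation}
The sets considered below then lie in balls of radius $crL^{n+1}\le1/4$, so we
may compute as in $\R^d$. The inner inclusion shows that $H_n(\Phi)$ is a
rigorous upper bound.

\begin{proposition}\label{lower}
If $\Phi$ is an $(r,c)$-enclosure of $f$ and \eqref{small} holds, then
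$h(f)\le H_n(\Phi)$.
\end{proposition}

\begin{proof}
Let $y=f(x)$ and $T=Df^n(y)$. For $w\in B_r$, we have
\[\|f^n(y+w)-f^n(y)-Tw\|\le\tfrac12L^{2n}r^2\le r/2.\]
Hence
\[\Phi^{n+1}(x)\supset\bigcup_{w\in B_r}B_r(f^n(y+w))\supset f^n(y)+TB_r+B_{r/2}.\]
The last set contains an ellipsoid with semi-axes
$\frac r2\max\{1,\sigma_i(T)\}$, so its volume is at least
$\Delta(T)\vol B_{r/2}$. Since $f$ preserves volume, integration gives
$H_n(\Phi)\ge h_n(f)\ge h(f)$.
\end{proof}

The outer inclusion shows that the crudeness of the enclosure costs only a
polynomial factor. The underlying count is related to the proof of Ruelle's
inequality \cite{Ru78}.

\begin{proposition}\label{upper}
If $\Phi$ is an $(r,c)$-enclosure of $f$ and \eqref{small} holds, then
\[H_n(\Phi)\le h_m(f)+\frac{2d^2m\log L+d\log(4c\sqrt d\,(n+1))}{n}
\quad\forall\,m\ge1.\]
\end{proposition}

\begin{proof}
Let $x_0=x$ and $x_{k+1}\in\Phi(x_k)$ for $0\le k\le n$. Put $y=f(x)$ and
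$e_k=x_{k+1}-f^k(y)$. By induction, $\|e_k\|\le crL^{k+1}$. Taylor's formula and
\eqref{small} yield
\[e_0=w_0,\quad e_{k+1}=Df(f^k(y))e_k+w_{k+1},\quad\text{where }\|w_k\|\le2cr.\]
Thus $e_n=\sum_{k=0}^nT_kw_k$ with $T_k=Df^{n-k}(f^k(y))$. Let $T$ be the
$d\times d(n+1)$ matrix $(T_0,\ldots,T_n)$. The set $\Phi^{n+1}(x)-f^n(y)$ lies
in the image under $T$ of a ball of radius $2cr\sqrt{n+1}$. By the Cauchy--Binet
formula,
\begin{equation}\label{gram}
\frac{\vol\Phi^{n+1}(x)}{\vol B_{r/2}}
\le(4c\sqrt{n+1})^d\sqrt{\det TT^\top}\le(4c\sqrt d\,(n+1))^d\,\Gamma,
\end{equation}
where $\Gamma$ is the largest modulus of a $d\times d$ minor of $T$.

Such a modulus has the form $\|T_{k_1}v_1\wedge\ldots\wedge T_{k_d}v_d\|$ with
unit vectors $v_i$ and $k_1\le\ldots\le k_d\le k_{d+1}:=n$. This product is
obtained by transporting $v_1$ from time $k_1$ to time $k_2$, taking the wedge
with $v_2$, transporting the result to time $k_3$, and so on. A wedge with a
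unit vector does not increase the norm, so the modulus is at most
\begin{equation}\label{minor}
\prod_{i=1}^d\Delta\big(Df^{k_{i+1}-k_i}(f^{k_i}(y))\big).
\end{equation}
For every residue modulo $m$, an orbit segment splits into blocks of length $m$
that start at times with this residue, and at most $2m$ single steps. Averaging
over the residues and using $\log\Delta\ge0$, we obtain
\[\log\Delta(Df^k(z))\le2dm\log L+\frac1m\sum_{t=0}^{k-1}\log\Delta(Df^m(f^t(z)))\]
for all $k$ and $z$. Applied to the factors in \eqref{minor}, this gives
\[\log\Gamma\le2d^2m\log L+\frac1m\sum_{t=0}^{n-1}\log\Delta(Df^m(f^t(y))).\]
It remains to insert this into \eqref{gram} and to integrate.
\end{proof}

The two estimates trap the output of the scheme.

\begin{theorem}\label{thm:conv}
Fix $c\ge1$, and let $\Phi_n$ be $(r_n,c)$-enclosures of $f$ with
$cr_nL^{2n+1}\le1$. Then $H_n(\Phi_n)\ge h(f)$ for all $n\ge2$, and
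$H_n(\Phi_n)\to h(f)$.
\end{theorem}

\begin{proof}
By Propositions \ref{lower} and \ref{upper}, all limit points lie in
$[h(f),h_m(f)]$ for every $m$, and $\inf_mh_m(f)=h(f)$.
\end{proof}

\subsection{An implementation in discrete time}

Partition $\T^d$ into $N^d$ half-open cubes $D_i$ with centers $z_i$. Their
diameter is at most $\rho:=d/N$. Choose rational points $\tilde z_i$ with
$\|\tilde z_i-f(z_i)\|\le\rho$, and define
\begin{equation}\label{phi:map}
\varphi(i):=\{j:\|z_j-\tilde z_i\|\le(L+3)\rho\},\qquad
\Phi(x):=\bigcup_{j\in\varphi(i)}D_j\quad\text{for }x\in D_i.
\end{equation}

\begin{proposition}\label{prop:map}
The map $\Phi$ in \eqref{phi:map} is a $(\rho,2L+5)$-enclosure of $f$.
\end{proposition}

\begin{proof}
For $x\in D_i$ and $x'\in D_j$, the numbers $\|x'-f(x)\|$ and
$\|z_j-\tilde z_i\|$ differ by at most $(L+2)\rho$. Both inclusions follow.
\end{proof}

Since $\vol\Phi^{n+1}(x)=N^{-d}\#\varphi^{n+1}(i)$ for $x\in D_i$, the numbers
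returned by Algorithm \ref{alg} converge to $h(f)$ from above.

\begin{algorithm}[t]
\DontPrintSemicolon
\KwIn{evaluations of $f$, rational bound $L$}
\KwOut{upper bounds $H_n$ converging to $h(f)$}
\For{$n\gets2$ \textbf{\textup{to}} $\infty$}{
$N\gets\lceil d(2L+5)L^{2n+1}\rceil$, \ $\rho\gets d/N$\;
evaluate $f$ once per box and build $\varphi$ from \eqref{phi:map}\;
$H_n\gets\frac{1}{nN^d}\sum_i\log\big(N^{-d}\#\varphi^{n+1}(i)/\vol B_{\rho/2}\big)$\;
\textbf{report} $H_n$\;
}
\caption{A box scheme for the metric entropy.\label{alg}}
\end{algorithm}

\subsection{An implementation in continuous time}

Let $f=\phi(1,\cdot)$, where $\phi$ is the flow of a divergence-free $C^2$
vector field $g$ on $\T^d$ with $\|g\|\le P$ and $\|Dg\|\le P$ for some $P\ge1$.
Choose a step size $\tau$ with $1/\tau\in\N$ and cubes of diameter at most
$\tau^2$. Following \cite{Ri17}, we take one Euler step per box and set
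\begin{equation}\label{phi:flow}
\varphi(i):=\{j:\|z_j-z_i-\tau g(z_i)\|\le6P^2\tau^2\},\quad
\Phi(x):=\!\!\bigcup_{j\in\varphi^{1/\tau}(i)}\!\!D_j\ \text{ for }x\in D_i.
\end{equation}

\begin{proposition}
The map $\Phi$ in \eqref{phi:flow} is a $(\tau,9P^2e^P)$-enclosure of $f$.
\end{proposition}

\begin{proof}
The local error of Euler's scheme is at most $\frac12P^2\tau^2$. For
$\|w\|\le\tau$, the points $x_k=\phi(k\tau,x)+k\tau w$, $0\le k\le1/\tau$,
therefore satisfy
\[\|x_{k+1}-x_k-\tau g(x_k)\|\le(\tfrac12P^2+P+1)\tau^2.\]
Replacing these points by the centers of their boxes adds at most $(2+P)\tau^2$.
So their boxes form a path of $\varphi$, and $f(x)+w\in\Phi(x)$.

Conversely, every path $(i_k)$ satisfies
$\|z_{i_{k+1}}-\phi(\tau,z_{i_k})\|\le7P^2\tau^2$. As $\phi(t,\cdot)$ is
$e^{Pt}$-Lipschitz, every point of $\Phi(x)$ is within
$e^P(\tau^2+7P^2\tau)+\tau^2\le9P^2e^P\tau$ of $f(x)$.
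\end{proof}

Hence Theorem \ref{thm:conv} also applies to flows.

\section{A discontinuity of the entropy}\label{sec:jump}

\subsection{A family of area-preserving maps}

Consider the automorphisms
\[A=\begin{pmatrix}5&2\\2&1\end{pmatrix},\qquad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\]
of $\T^2$, which satisfy $JAJ^{-1}=A^{-1}$. In positively oriented orthonormal
eigencoordinates, we have $A(x,y)=(e^\lambda x,e^{-\lambda}y)$ with
$\lambda=\log(3+2\sqrt2)>1.7$. We write $\mu:=e^{2\lambda}>30$. Near the origin,
we use the polar angle $\theta$ and the variable $s=\frac12(x^2+y^2)$, so that
$dx\wedge dy=ds\wedge d\theta$ and $xy=s\sin2\theta$.

Fix $q\in\N$ and a rational number $a>0$. We take $a$ so small that the disc
$\{s\le\mu^2a\}$ is embedded in $\T^2$, and that the projection $\Sigma$ of the
segment $\{x=0,\ |y|\le2\}$ to $\T^2$ meets this disc only in its diameter
$\{x=0\}$. This is possible because the segment has irrational slope.

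As in \cite{BT19}, we replace the origin by a disc. Let
\[M:=X\cup Y,\qquad X:=\T^2\setminus\{0\},\qquad Y:=\{-a\le s\le0\},\]
where a chart around $Y$ is given by
\[(\xi,\eta)=\sqrt{2u}\,(\cos\theta,\sin\theta),\qquad u:=s+a.\]
Then $M$ is a torus with a smooth area form, $\area X=1$ and $\area Y=2\pi a$.
The map $J$ extends to $M$ as the rotation $\theta\mapsto\theta+\pi/2$ of $Y$.

\medskip

Choose computable smooth functions $b:[-1,\infty)\to\R$ and $\chi:\R\to[0,1]$
such that
\begin{itemize}
\item $b(t)=t$ for $t\ge-\frac13$, \ $b(t)=-(1+t)$ for $t\le-\frac23$, and
$b(t)\le-\frac14$ in between;
\item $\chi(t)=1$ for $|t|\le\frac16$, and $\chi(t)=0$ for $|t|\ge\frac13$.
\end{itemize}
For $\delta\ge0$, consider the Hamiltonian system
\begin{equation}\label{ham}
\dot s=\lambda\,\partial_\theta E,\quad\dot\theta=-\lambda\,\partial_sE,\qquad
E:=a\,b(s/a)\sin2\theta+\delta\,\chi(s/a)\cos2\theta.
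\end{equation}
For $s\ge a/3$, we have $E=xy$, and the flow is
$(e^{\lambda t}x,e^{-\lambda t}y)$. For $u\le a/3$, we have $E=-\xi\eta$, and
the flow is $(e^{-\lambda t}\xi,e^{\lambda t}\eta)$.

Let $U:=\{s<\mu a\}$. We define $G_\delta$ as the time-one map of \eqref{ham} on
$U$ and as $A$ on $M\setminus U$. The two definitions agree for
$\mu a/3\le s\le\mu a$. Hence $G_\delta$ is an area-preserving diffeomorphism of
$M$ that depends smoothly on $\delta$. Since $E\circ J=-E$, it is reversible:
\begin{equation}\label{rev}
J\circ G_\delta=G_\delta^{-1}\circ J.
\end{equation}

\medskip

Finally, we insert a quarter turn near the center of $Y$. Let
\[u_j:=\Big(1+\frac jq\Big)\frac{a}{6\mu},\qquad V:=\{u\le u_q\},\qquad
V_j:=\{u<u_{j+1}\}.\]
Fix a computable smooth function $\omega$ with $\omega=1$ on $(-\infty,0]$ and
$\omega=0$ on $[1,\infty)$. For $0\le j<q$, let $S_j$ be the area-preserving
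twist that increases $\theta$ by
$\frac\pi2\,\omega\big((u-u_j)/(u_{j+1}-u_j)\big)$. It equals $J$ on
$\{u\le u_j\}$ and the identity outside $V_j$. The maps we are interested in are
\[F_{\delta,j}:=G_\delta\circ S_j.\]
For $\delta=0$, the twist has no influence on the orbits in $X$.

\begin{lemma}\label{lem:zero}
There is a constant $C_q$, independent of $a$ and $j$, such that
$\Lambda_{F_{0,j}}=\lambda$ almost everywhere on $X$ and
$\Lambda_{F_{0,j}}\le C_q$ almost everywhere on $Y$.
\end{lemma}

\begin{proof}
For $\delta=0$, we have $E=xy$ on $X\cap U$. So $X$ and $Y$ are invariant, and
$F_{0,j}=A$ on $X$. The metrics of $M$ and $\T^2$ are equivalent on compact
subsets of $X$, to which almost every orbit returns infinitely often. This gives
the first claim. The scaling $u\mapsto u/a$ conjugates $F_{0,j}|_Y$ to one of
$q$ smooth maps of a closed disc that do not depend on $a$. This gives the
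second claim.
\end{proof}

\subsection{Escape from the chaotic region}

For $\delta>0$, the circle $\{s=0\}$ is no longer invariant. We show that almost
every orbit in $X$ eventually crosses it. The proof uses Katok's slow-down
equations \cite{Ka79} and a monotone quadratic form in the spirit of
\cite{Wo85}.

\begin{proposition}\label{prop:escape}
If $\delta>0$ is sufficiently small, then for almost every $z\in X$, both the
forward and the backward orbit of $z$ under $G:=G_\delta$ meet $V$.
\end{proposition}

\begin{proof}
\emph{Step 1: The opening.} Define
\[R(s):=\sqrt{a^2b(s/a)^2+\delta^2\chi(s/a)^2},\qquad
O:=\{z\in U:|E(z)|<\delta\}.\]
Solutions of \eqref{ham} satisfy $\dot s^2=4\lambda^2(R^2-E^2)$. If
$\delta<a/6$, then $R\ge\delta$ wherever $u\ge\delta$. Hence, along the solution
through a point of $O$, the variable $s$ decreases in one of the two time
directions, at a speed bounded away from zero, until $u\le\delta$. At the next
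integer time in this direction, we have $u\le\mu\delta\le u_q$. So every
$G$-orbit that meets $O$ also meets $V$.

Let $K$ be the set of points of $X$ whose full orbit avoids $O$. By the
Poincar\'e recurrence theorem, it suffices to show that $\area K=0$. Assume that
$\area K>0$.

On the circle $\{s=0\}$, we have $E=\delta\cos2\theta$. So this circle lies in
$O$, except for four equilibria. As $E$ is conserved, solutions that start in
$U\setminus O$ cannot cross the circle. Thus $K$ is invariant, and the solution
segments joining consecutive points of an orbit in $K$ lie in $X$. Since $O$ is
open, the set $\overline K\setminus K$ contains at most the four equilibria.

\smallskip
\emph{Step 2: A monotone quadratic form.} For $s>0$, define
$\alpha(s)\in[0,\pi/2)$ by $\tan\alpha=\delta\chi(s/a)/s$. Then
$E=R\sin(2\theta+\alpha)$. On $(0,a/6]$, we have $R=\sqrt{s^2+\delta^2}$, and on
$[a/6,\infty)$, the function $R(s)-s$ tends to zero in $C^2$ as $\delta\to0$.
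So for small $\delta$, the map
\[\Theta(s,\theta):=\big(R(s),\theta+\tfrac12\alpha(s)\big),\]
which is the identity for $s\ge a/3$, extends to a diffeomorphism from $X$ onto
$\T^2\setminus\{s\le\delta\}$. In the remainder of the proof, $(x,y)$ denotes
the eigencoordinates in the image of $\Theta$. In these coordinates, we have
$R=\frac12(x^2+y^2)$ and $E=xy$, and \eqref{ham} becomes
\begin{equation}\label{slow}
\dot x=\lambda\psi(R)x,\quad\dot y=-\lambda\psi(R)y,\qquad\psi(R(s)):=R'(s)>0.
\end{equation}
For a tangent vector $v=(v_1,v_2)$, let $Q(v):=v_1^2-v_2^2$. The variational
equation of \eqref{slow} gives
\[\frac{d}{dt}Q(v)=2\lambda\big(\psi\,\|v\|^2+\psi'\,(xv_1+yv_2)^2\big).\]
For $s\le a/6$, the function $\psi(R)=\sqrt{1-\delta^2/R^2}$ is increasing. For
$s\ge a/6$, we have $\psi\to1$ and $R\psi'\to0$ uniformly as $\delta\to0$. So
the right-hand side is positive for $v\ne0$ when $\delta$ is small. Outside $U$,
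where $G=A$, we have
\[Q(Av)-Q(v)=(\mu-1)v_1^2+(1-\mu^{-1})v_2^2\ge\tfrac12\|v\|^2.\]
Altogether, every nonzero vector $v$ at a point $z\in K$ satisfies
\begin{equation}\label{mono}
Q(DGv)>Q(v),\quad\text{and}\quad Q(DGv)\ge\tfrac32Q(v)\ \text{ if }z\notin U.
\end{equation}

\smallskip
\emph{Step 3: Unstable manifolds are long.} By \eqref{slow}, every orbit in $K$
that starts in $U$ with $|E|>\delta$ leaves $U$, and $\{|E|=\delta\}$ is a null
set. By Birkhoff's theorem, almost every orbit in $K$ therefore visits the
compact set $M\setminus U$ with positive frequency in both time directions.
Applying \eqref{mono} to a vector with $Q(v)>0$, we see that $\Lambda_G>0$
almost everywhere on $K$. So (E2) applies.

For almost every $z\in K$, the backward orbit of any $z'\in W^u(z)$ is
asymptotic to that of $z$. Hence it visits the compact set
$X\setminus\{s<a\}$ infinitely often. In particular, $z'$ is not one of the four
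equilibria, and so $W^u(z)\subset K$. If $v\ne0$ is tangent to $W^u(z)$ at $z'$,
then $Q(DG^{-n}v)\to0$ along the times of these visits. By \eqref{mono}, this
forces $Q(v)>0$.

Let $\ell(z)\in(0,\infty]$ be the length of $W^u(z)$ measured with $\sqrt Q$. By
\eqref{mono}, we have $\ell\circ G\ge\ell$, with strict inequality where $\ell$
is finite. Since $G$ preserves a finite measure, $\ell\circ G=\ell$ almost
everywhere on $K$. Hence $\ell=\infty$ almost everywhere on $K$.

\smallskip
\emph{Step 4: A long unstable manifold reaches the opening.} Fix $z$ with
$\ell(z)=\infty$ and the properties from Step 3. Since $0<Q(v)\le v_1^2$ for
nonzero tangent vectors, a lift of $\Theta(W^u(z))$ to $\R^2$ is a graph over an
unbounded interval of the $x$-axis, with slope of modulus less than one. Pick a
point $(x_0,y_0)$ on this graph such that $[x_0-1,x_0+1]$ lies in the interval,
and a lattice point within distance one of it. The graph crosses the vertical
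line through the lattice point at distance at most two from the lattice point.
So there is $z'\in W^u(z)\subset K$ with $\Theta(z')\in\Sigma$.

If $z'\in U$, then $E(z')=xy=0$ by the choice of $a$, so $z'\in O$. Otherwise,
the iterates of $z'$ move along $\Sigma$ under $A$ until they enter $U$. They do
so at a point with $s\ge a$ and $E=xy=0$, which again lies in $O$. Both cases
contradict $z'\in K$.
\end{proof}

\subsection{Time reversal}

It is classical that an orbit of a reversible map is periodic if it meets the
symmetry set twice (see \cite{De76}). In our maps, the disc $\{u\le u_j\}$ acts
like a symmetry set with nonempty interior.

\begin{proposition}\label{prop:per}
For every sufficiently small $\delta>0$, there is $j\in\{0,\ldots,q-1\}$ such
that the periodic points of $F_{\delta,j}$ cover a subset of $X$ of area at
least $1-2/q$.
\end{proposition}

\begin{proof}
Write $G=G_\delta$. By Proposition \ref{prop:escape}, the forward $G$-orbit of
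almost every $z\in X$ has a first point $z^+=(\xi,\eta)$ in $V$. The solution of
\eqref{ham} that leads from the last preceding point in $X$ to $z^+$ crosses
$\{s=0\}$. Hence $|\xi\eta|=|E(z^+)|\le\delta$, so that $\xi^2\le\delta$ or
$\eta^2\le\delta$.

Since $\mu u_q=a/3$, the flow is linear for one unit of time before and after
$z^+$. Take $\delta$ so small that $\mu\delta/2+u_q/\mu<u_0$. If
$\xi^2\le\delta$, then $u(G^{-1}z^+)<u_0$, which contradicts the definition of
$z^+$. So $\eta^2\le\delta$, and $u(Gz^+)<u_0$. It follows that the first point
of the forward orbit in $V_j$ is $z^+$ or $Gz^+$, and that it lies in
$\{u\le u_j\}$ unless $z$ belongs to
\[X_j:=\{z\in X:u_j<u(z^+)<u_{j+1}\}.\]
These $q$ sets are disjoint, so $\area X_j\le1/q$ for some $j$. By \eqref{rev},
the same conclusion holds for the backward orbit unless $z\in JX_j$.

Fix this $j$, and write $F=F_{\delta,j}$. For almost every
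$z\in X\setminus(X_j\cup JX_j)$, we have found an orbit segment
$p,Gp,\ldots,G^np$ through $z$ whose endpoints lie in $\{u\le u_j\}$ and whose
other points lie outside $V_j$. Both of these sets are invariant under $J$.
Since $S_j=J$ on the former and $S_j$ is the identity outside the latter, we
have
\[F^k(J^{-1}p)=G^kp\quad\text{for }1\le k\le n.\]
Using \eqref{rev}, we obtain in the same way
\[F^k(G^np)=G^kJG^np=JG^{n-k}p\quad\text{for }1\le k\le n.\]
Thus $F^{2n}(J^{-1}p)=J^2(J^{-1}p)$. The involution $J^2$ commutes with $G$ and
$S_j$, and hence with $F$. So $F^{4n}(J^{-1}p)=J^{-1}p$, and $z$ lies on this
periodic orbit.
\end{proof}

Now we can prove that the entropy jumps.

\begin{theorem}\label{thm:jump}
For every $\eps>0$, there are area-preserving diffeomorphisms $F_\delta$ of
$\T^2$, $\delta\in[0,1]$, such that $(\delta,z)\mapsto F_\delta(z)$ is
$C^\infty$ and computable, and
\[h(F_0)>3/2,\qquad h(F_{2^{-l}})<\eps\quad\text{for infinitely many }l\in\N.\]
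For these $l$, the periodic points of $F_{2^{-l}}$ have area larger than
$1-\eps$.
\end{theorem}

\begin{proof}
Choose $q$ with $2\lambda/q<\eps/4$. Then choose $a$ so small that
$2\pi a\,(1+C_q)<\eps/4$ and $\lambda/(1+2\pi a)>3/2$. Some index $j$ is
provided by Proposition \ref{prop:per} for infinitely many of the values
$\delta=2^{-l}$. Put $F_\delta:=F_{\delta,j}$. By Lemma \ref{lem:zero} and (E1),
\[h(F_0)\ge\lambda/(1+2\pi a)>3/2.\]

Let $\delta$ be one of these values, and let $Z$ be the invariant set of
nonperiodic points of $F_\delta$. Then $\area Z\le2/q+2\pi a<\eps$. A periodic
point with positive exponent is hyperbolic, and there are only countably many
such points. So $\Lambda_{F_\delta}=0$ almost everywhere outside $Z$. With
integrals taken with respect to area, (E1) gives for every $m$
\[h(F_\delta)\le\int_Z\tfrac1m\log\Delta(DF_\delta^m)
\le\int_Z\Lambda_{F_0}
+\big\|\tfrac1m\log\Delta(DF_\delta^m)-\Lambda_{F_0}\big\|_{L^1}.\]
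By Lemma \ref{lem:zero}, the first term on the right is at most
$2\lambda/q+2\pi aC_q<\eps/2$. The second term is less than $\eps/2$ if we first
take $m$ large and then $\delta$ small.

It remains to pass from $M$ to the standard torus. Let $\sigma$ be a computable
smooth function with $\sigma'>0$, $\sigma(s)=s+a$ near $-a$, and $\sigma(s)=s$
for $s\ge a$. The map $(s,\theta)\mapsto(\sigma(s),\theta)$ identifies $M$ with
$\T^2$ and turns the normalized area into a measure with a computable smooth
density $w>0$. With $\bar w(t_1):=\int_0^1w(t_1,t)\,dt$, the diffeomorphism
\[(t_1,t_2)\mapsto\Big(\int_0^{t_1}\bar w(t)\,dt,\
\frac1{\bar w(t_1)}\int_0^{t_2}w(t_1,t)\,dt\Big)\]
of $\T^2$ has Jacobian $w$, so it takes this measure to Lebesgue measure. The
conjugated family is obtained from computable smooth functions by composition,
inversion, integration and the solution of differential equations on bounded
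time intervals. Hence it is computable, together with all derivatives.
\end{proof}

The topology of the torus plays no role. To see this, we use the passage to the
disc from \cite{Ka79} and \cite{BT19}.

\begin{corollary}\label{cor:surfaces}
For every closed connected surface with a smooth probability measure and every
$\eps>0$, there is a $C^\infty$ family of measure-preserving diffeomorphisms
$F_\delta$ with $h(F_0)>3/2$ and $\liminf_{\delta\to0}h(F_\delta)\le\eps$. In
particular, the metric entropy is discontinuous in the $C^r$ topology for every
$r\le\infty$.
\end{corollary}

\begin{proof}
The periodic orbits from Proposition \ref{prop:per} stay in $\{u>u_q/\mu^2\}$,
and the solution segments used along them stay in $\{u>u_q/\mu^3\}$. We may
therefore cut off $E$ and the twist angle of $S_j$ inside $\{u<u_q/\mu^3\}$, by
a factor depending only on $u/a$, so that all maps become the identity near the
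center of $Y$.

The three points of order two in $\T^2$ are fixed by $A$. We replace each of
them by a disc of area $2\pi a$, on which we use the cut-off system \eqref{ham}
with $\delta=0$. This does not change the dynamics on the rest of $X$. The
estimates in the proof of Theorem \ref{thm:jump} remain valid with four discs in
place of one.

The involution $J^2$ commutes with the new maps. Its fixed points are the four
centers, near which the maps are the identity. Hence the maps descend to smooth
area-preserving maps of the quotient sphere with the same exponents. After
removing a small disc around one center, we obtain a family supported in the
interior of a disc. By Moser's theorem \cite{Mo65}, this disc can be embedded in
the given surface with constant Jacobian and with an image of measure
arbitrarily close to one. We extend the maps by the identity.
\end{proof}

\section{Limits of computation}\label{sec:comp}

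We first record what the box scheme can certify.

\begin{lemma}\label{lem:semi}
There is an algorithm that takes a program for a volume-preserving
diffeomorphism $f$ of $\T^d$ and a rational number $\beta$, and halts if and
only if $h(f)<\beta$.
\end{lemma}

\begin{proof}
Run Algorithm \ref{alg}, compute $H_n$ within $1/n$, and stop when this
approximation is less than $\beta-1/n$. Theorem \ref{thm:conv} and Proposition
\ref{prop:map} show that this happens if and only if $h(f)<\beta$.
\end{proof}

From now on, $F_\delta$ is the family from Theorem \ref{thm:jump} with
$\eps=1/4$. By upper semicontinuity, there is a rational $\delta_*>0$ with
\begin{equation}\label{usc}
h(F_\delta)\le h(F_0)+\tfrac14\quad\forall\,\delta\in[0,\delta_*].
\end{equation}
Theorem \ref{thm:jump} does not say at which parameters the entropy is small,
but the box scheme finds such parameters. Given $k$, we run the algorithm from
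Lemma \ref{lem:semi} with $\beta=1/4$ in parallel on all maps $F_{2^{-l}}$ with
$2^{-l}\le\min\{2^{-k},\delta_*\}$, until one run halts. This defines a
computable sequence of rational numbers $\delta_k$ with
\begin{equation}\label{seq}
0<\delta_k\le\min\{2^{-k},\delta_*\}\quad\text{and}\quad h(F_{\delta_k})<\tfrac14.
\end{equation}

\begin{theorem}\label{thm:noalg}
No algorithm, given a program for a $C^\infty$ area-preserving diffeomorphism
$f$ of $\T^2$, returns a number within $1/2$ of $h(f)$. The property $h(f)<1$ is
semi-decidable, and the halting problem reduces to it.
\end{theorem}

\begin{proof}
For a Turing machine $\mathcal T$, let $\gamma:=\delta_k$ if $\mathcal T$ halts
at step $k$, and $\gamma:=0$ if it never halts. Simulating $k$ steps of
$\mathcal T$ determines $\gamma$ within $2^{-k}$. So a program for $F_\gamma$
can be computed from $\mathcal T$. If $\mathcal T$ halts, then
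$h(F_\gamma)<1/4$, and otherwise $h(F_\gamma)>3/2$. An approximation within
$1/2$ would tell the two cases apart. Semi-decidability is Lemma \ref{lem:semi}.
\end{proof}

With one more dimension, all Turing machines fit into a single map.

\begin{theorem}\label{thm:single}
There is a computable $C^\infty$ volume-preserving diffeomorphism of $\T^3$
whose metric entropy is not a computable real number.
\end{theorem}

\begin{proof}
Let $(\mathcal T_i)_{i\ge1}$ be an effective enumeration of all Turing machines.
Put $\gamma_i:=\delta_{i^2+k}$ if $\mathcal T_i$ halts at step $k$, and
$\gamma_i:=0$ if it never halts. Choose a computable smooth function
$\zeta:\R\to[0,1]$ with support in $(0,1)$ and $\zeta=1$ on $[1/4,3/4]$, and
define
\[\delta(t):=\sum_{i\ge1}\gamma_i\,\zeta(2^it-1),\qquad
F(z,t):=(F_{\delta(t)}(z),t),\qquad t\in[0,1].\]
The summands have disjoint supports, and $\gamma_i\le2^{-i^2}$. Hence $F$ is a
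computable $C^\infty$ volume-preserving diffeomorphism of $\T^3$. Since every
torus $\T^2\times\{t\}$ is invariant,
\[h(F)=\int_0^1h(F_{\delta(t)})\,dt.\]

Let $F^{(i)}$ be defined in the same way with the $i$-th summand omitted. A
program for $F^{(i)}$ can be computed from $i$. If $\mathcal T_i$ never halts,
then $F^{(i)}=F$. If it halts, we apply \eqref{seq} on the middle half of
$[2^{-i},2^{1-i}]$ and \eqref{usc} on the rest of this interval, and find
\[h(F^{(i)})-h(F)\ge2^{-i}\big(\tfrac12\cdot\tfrac54-\tfrac12\cdot\tfrac14\big)
=2^{-i-1}.\]
Suppose that $h(F)$ is computable. Then we can compute rational numbers
$\beta_i$ with $h(F)<\beta_i<h(F)+2^{-i-1}$. The algorithm from Lemma
\ref{lem:semi} halts on $(F^{(i)},\beta_i)$ if and only if $\mathcal T_i$ does
not halt. This is impossible, because the complement of the halting problem is
not semi-decidable.
\end{proof}

\section{Conclusion}

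The crude box enclosures that approximate attractors also approximate the metric
entropy of a conservative system from above. No computable stopping rule can
turn these bounds into approximations of prescribed accuracy, and no other
method can do better on the class of $C^\infty$ area-preserving maps. The
obstruction already occurs in one smooth family. For suitable arbitrarily small
parameters, its members are indistinguishable from a chaotic map over any given
time span, although most of their orbits are periodic.

\medskip

Some questions remain open. Our maps coincide with a rigid rotation composed
with a linear saddle on an open set, so they are not real analytic, and we make
no claim about particular analytic families such as the standard map. We make
the entropy of the perturbed maps smaller than a prescribed number, but we do
not know whether it can be made zero. Nor have we shown that the single example
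of Theorem \ref{thm:single} exists in dimension two.

\end{document}
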